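\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Sharp moment growth for stochastic heat equations\\ in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\partial_t u=-(-\Delta)^{\alpha/2}u+\lambda u\dot F$ on $\R^d$ in the critical cases $\alpha=d\in\{1,2\}$, as the noise becomes white. We prove that the ratio of the $(n+1)$th to the $n$th moment Lyapunov exponent converges, as $n\to\infty$, to $\exp(2\pi d^2/\|Q\|_2^2)$, where $Q$ is the ground state of $(-\Delta)^{d/2}Q+Q=Q^3$. In the plane this number is about $8.567$, and the result establishes a prediction of Hammer and Son for the binding energies of attractive bosons. We deduce the exact doubly exponential growth rate of the moments of the critical two-dimensional stochastic heat flow, and we show that its upper tail is $\exp\{-(\|Q\|_2^2/8\pi+o(1))\log z\log\log z\}$.
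\end{abstract}

\section{Introduction and main results.}

Consider the equation
\begin{equation*}
\frac{\partial u_t(x)}{\partial t}=-(-\Delta)^{\alpha/2}u_t(x)+\lambda\sigma(u_t(x))\dot F(t,x),\qquad x\in\R^d,\ t>0,
\end{equation*}
where $\sigma(u)$ is comparable to $u$, and $\dot F$ is a Gaussian noise which is white in time and has spatial covariance $|x-y|^{-\beta}$ with $\beta<\alpha$. Foondun, Liu and Omaba \cite{FLO} proved that the second moment grows exponentially at a rate of order $\lambda^{2\alpha/(\alpha-\beta)}$, even from compactly supported data. They left open the question of sharp results for higher moments. For $\beta<\alpha$ much is now known. The $n$th moment grows at a rate of order $\lambda^{2\alpha/(\alpha-\beta)}n^{1+\alpha/(\alpha-\beta)}$, and there are exact constants for the linear equation with $\alpha=2$; see \cite{Chen,Kim}.

Both exponents blow up at $\beta=\alpha$. White noise scales like $\beta=d$, so it reaches this endpoint when $\alpha=d$. The purpose of this paper is to find the sharp behaviour of the high moments there. From now on $d\in\{1,2\}$, and the equation is
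\begin{equation}\label{main}
\frac{\partial u_t(x)}{\partial t}=-(-\Delta)^{d/2}u_t(x)+\lambda u_t(x)\dot F(t,x),\qquad
\E[\dot F(t,x)\dot F(s,y)]=\delta_0(t-s)f(x-y).
\end{equation}
The covariance $f$ is a smooth, compactly supported probability density. The initial function $u_0$ is bounded, nonnegative and not almost everywhere zero. The moment Lyapunov exponents are
\begin{equation*}
\gamma_n(\lambda):=\lim_{t\to\infty}\frac1t\log\E[u_t(x)^n],\qquad n\geq2.
\end{equation*}
We will see that the limit exists and depends on neither $x$ nor $u_0$.

Let $Q$ be the positive radial ground state of $(-\Delta)^{d/2}Q+Q=Q^3$ on $\R^d$, and put
\begin{equation*}
a:=\|Q\|_2^2,\qquad \omega:=\frac1{2\pi d^2},\qquad \kappa:=\frac1{\omega a}=\frac{2\pi d^2}{\|Q\|_2^2}.
\end{equation*}
For $d=2$, $Q$ is the Townes soliton, and numerically $a\approx11.70$, $\kappa\approx2.148$ and $e^\kappa\approx8.567$. Our main result is the following.

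\begin{theorem}\label{thm:ratio}
For each $n\ge2$ the limit $b_n:=\lim_{\lambda\to0}\gamma_n(\lambda)/\gamma_2(\lambda)$ exists and does not depend on $f$. There is a constant $c$ such that
\begin{equation}\label{bn}
\kappa n-c\log n\le\log b_n\le\kappa n+cn^{3/4}\quad\text{for all}\quad n\ge2.
\end{equation}
Moreover, as $n\to\infty$,
\begin{equation}\label{ratio}
\frac{b_{n+1}}{b_n}=e^{\kappa}+O(n^{-1/8}).
\end{equation}
\end{theorem}

The number $\gamma_n(\lambda)$ is also the binding energy of $n$ bosons with pair potential $-\lambda^2f$. For $d=2$, $b_n$ is thus the binding energy of the planar delta-Bose gas of \cite{DFT,DR}, in units of the two-body one. Rajeev \cite{Rajeev} predicted that it grows exponentially in $n$. Hammer and Son \cite{HS} predicted that $b_{n+1}/b_n$ tends to the constant in \eqref{ratio}, and this is supported by the numerical work \cite{BP}. The resolvent estimates in \cite{DFT,DR,GQT} give $b_n\le e^{cn^2}$. We do not know of an earlier proof of \eqref{ratio}, or of $\log b_n\sim\kappa n$.

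We next pass to white noise. Let $u^\eps$ solve \eqref{main} with $f$ replaced by $f_\eps(x):=\eps^{-d}f(x/\eps)$, and with noise level $\lambda_\eps$. Its Lyapunov exponents are $\eps^{-d}\gamma_n(\lambda_\eps)$. The {\it critical window} is defined by
\begin{equation}\label{window}
\eps^{-d}\gamma_2(\lambda_\eps)\to\vartheta\in(0,\infty)\quad\text{as}\quad\eps\to0.
\end{equation}
By \eqref{gamma} below, this says that $\lambda_\eps^{-2}-\omega\log\eps^{-d}$ converges. Fix $t>0$ and a nonnegative, nonzero $\varphi\in C_c(\R^d)$, and set
\begin{equation*}
X_\eps:=\int_{\R^d}u^\eps_t(x)\varphi(x)\,\d x.
\end{equation*}
These variables are nonnegative and have the same mean, so they are tight. When $d=2$, $f$ comes from mollifying white noise and $u_0$ is continuous, Tsai \cite{Tsai} showed that they converge in law. After the time change $t\mapsto2t$, the limit is the critical stochastic heat flow of Caravenna, Sun and Zygouras \cite{CSZ}, tested against $u_0\otimes\varphi$. The next two theorems apply in particular to that flow.

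\begin{theorem}\label{thm:moments}
Assume \eqref{window}, and let $X$ be any limit point in law of $X_\eps$. Then all moments of $X$ are finite, and $\log\E X^n=t\vartheta b_n+O(n\sqrt{b_n})$ as $n\to\infty$. Consequently
\begin{equation*}
\lim_{n\to\infty}\frac{\log\log\E X^n}{n}=\kappa\qquad\text{and}\qquad\lim_{n\to\infty}\frac{\log\E X^{n+1}}{\log\E X^n}=e^\kappa.
\end{equation*}
\end{theorem}

\begin{theorem}\label{thm:tail}
For $X$ as in Theorem \ref{thm:moments},
\begin{equation*}
\lim_{z\to\infty}\frac{\log\P(X>z)}{\log z\,\log\log z}=-\frac1\kappa.
\end{equation*}
\end{theorem}

For $d=2$, finiteness of all moments is due to Gu, Quastel and Tsai \cite{GQT}. The closest earlier work is that of Ganguly and Nam \cite{GN}. They proved $\E X^n\ge\exp(e^{cn})$ for some $c>0$, and combined it with the upper bound $\exp(e^{c'n^2})$ to obtain tail estimates whose two sides do not match. High moments of planar polymers below the critical window are studied in \cite{CN}. The constant $a$ is also known to be the stability threshold for planar bosons with a mean-field attraction whose range is a suitable power of $1/n$; see \cite{LNR,NR}. In our problem the range goes to zero first.

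Let us outline the argument. By the Birman--Schwinger principle, $\gamma_n$ is determined by the norm of a matrix of operators indexed by pairs of particles. As in \cite{DFT,DR,GQT}, the diagonal carries the logarithmic divergence, and each of the other entries is bounded. Adding up the entries in a row gives $cn^2$. We show instead that the off-diagonal part has norm at most $n/a+o(n)$. Call a particle fast if it carries more than a small fraction $\delta$ of the {\it total} kinetic energy. A collision of two slow particles hardly changes that energy, so these collisions obey a mean-field bound, with the sharp constant, on each energy scale separately. There are at most $1/\delta$ fast particles, which makes the other collisions negligible. Splitting momenta into low and high is customary in works such as \cite{LNR,NR}. Letting the threshold move with the total energy is what makes our bound uniform in $\eps$.

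This leads to \eqref{bn}, which is far too coarse to give \eqref{ratio} by itself. The second ingredient is to replace one particle by two conditionally independent copies of itself. This shows that $(n+2)(n+1)n(n-1)\log(b_{n+1}/b_n)$ is nondecreasing, and a Tauberian argument finishes the proof.

The paper is organised as follows. Section 2 sets up the spectral problem and collects some estimates. Theorem \ref{thm:ratio} is proved in Section 3, and Theorems \ref{thm:moments} and \ref{thm:tail} in Section 4. In Section 5 we let $n$ grow as $\lambda\to0$, and find the order at which moments explode below the critical window. We write $c,c_1,\dots$ for positive constants which may change from line to line. They do not depend on $n$ or $\eps$ unless this is indicated.

\section{Preliminaries}

Let $P_t=e^{-t(-\Delta)^{d/2}}$, with kernel $p_t$, and let $\sE(\psi)=\|(-\Delta)^{d/4}\psi\|_2^2$. We use the following facts from \cite{Weinstein} for $d=2$ and \cite{FL} for $d=1$. The function $Q$ is positive and bounded, it belongs to $H^2(\R^d)$, and it gives equality in the Gagliardo--Nirenberg inequality
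\begin{equation}\label{GN}
\|\psi\|_4^4\le\frac2a\,\sE(\psi)\|\psi\|_2^2.
\end{equation}
Throughout, $L:=\log\eps^{-d}$. On $L^2(\R^{nd})$ we define
\begin{equation*}
T:=\sum_{i=1}^n(-\Delta_i)^{d/2},\qquad V:=\sum_{i<j}f_\eps(x_i-x_j),\qquad H:=T-\lambda^2V,\qquad\Gamma:=-\inf\operatorname{spec}H.
\end{equation*}
Let $Z_{s,t}(g,h)$ be the integral against $h$, at time $t$, of the solution with covariance $f_\eps$ started from $g$ at time $s$. The Feynman--Kac formula gives the following standard facts. The $Z_{s,t}$ are nonnegative kernels with mean $P_{t-s}$, stationary in space and time. They compose over adjacent time intervals and are independent over disjoint ones. Finally,
\begin{equation}\label{FK}
\E\prod_{i=1}^nZ_{0,t}(g_i,h_i)=\ip{g_1\otimes\dots\otimes g_n,\,e^{-tH}h_1\otimes\dots\otimes h_n}.
\end{equation}

The first lemma relates moments to $\Gamma$. It uses two classical devices, Davies' weights and IMS localisation. We write $B_R$ for the ball of radius $R$ about the origin in $\R^d$.

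\begin{lemma}\label{lem:spec}
Let $R\ge1$.
\begin{itemize}
\item[(a)] If $h\geq 0$ and $(1+|x|)^{3d/4}h\in L^2$, then $\E Z_{0,t}(1,h)^n\le c(R,h)^n e^{t(\Gamma+cnR^{-d})}$.
\item[(b)] There is $\Psi\ge0$ with $\|\Psi\|_2=1$ and $\ip{\Psi,H\Psi}\le-\Gamma+cnR^{-d}$ such that, for all $t>0$,
\begin{equation*}
\E Z_{0,t}(\1_{B_R},\1_{B_R})^n\ge\|\Psi\|_1^2\,e^{t(\Gamma-cnR^{-d})}.
\end{equation*}
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $w(x)=\min\{(1+|x|/R)^{3d/4},N\}$. For real $\psi$, the difference $\sE(\psi)-\sE(w\psi,\psi/w)$ equals $\int|\nabla\log w|^2\psi^2$ if $d=2$. If $d=1$ it equals
\begin{equation*}
\frac1{2\pi}\iint\frac{(w(x)-w(y))^2}{w(x)w(y)}\,\frac{\psi(x)\psi(y)}{|x-y|^2}\,\d x\,\d y,
\end{equation*}
and the first fraction in the integrand is at most $c\min(r^2,r^{3/4})$ with $r=|x-y|/R$. In both cases the difference is at most $cR^{-d}\|\psi\|_2^2$. Differentiating the squared norm in $t$, we get
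\begin{equation*}
\|w^{\otimes n}e^{-tH}h^{\otimes n}\|_2\le e^{t(\Gamma+cnR^{-d})}\|wh\|_2^n.
\end{equation*}
Let $N\to\infty$. Then $1/w\in L^2$, and (a) follows from \eqref{FK} and the Cauchy--Schwarz inequality.

(b) Take a real $\chi\in C_c^\infty(B_R)$ with $\|\chi\|_2=1$ and $\sE(\chi)\le cR^{-d}$. For $z\in\R^{nd}$ put $\chi_z(x)=\prod_i\chi(x_i-z_i)$. With unitary Fourier transforms, $\int|\widehat{\chi_z\Phi}|^2\d z=|\hat\chi_0|^2*|\hat\Phi|^2$. Since $|\hat\chi|^2$ is even, this gives
\begin{equation*}
\int\ip{\chi_z\Phi,H\chi_z\Phi}\,\d z\le\ip{\Phi,H\Phi}+n\sE(\chi)\|\Phi\|_2^2,\qquad\int\|\chi_z\Phi\|_2^2\,\d z=\|\Phi\|_2^2.
\end{equation*}
So for some $z$, the lowest Dirichlet eigenvalue of $H$ on $\Omega=\prod_i(z_i+B_R)$ is at most $-\Gamma+cnR^{-d}$. Let $\Psi\ge0$ be a corresponding normalised eigenfunction. The killed semigroup is dominated by $e^{-tH}$, so $\ip{\1_\Omega,e^{-tH}\1_\Omega}\ge\|\Psi\|_1^2e^{t(\Gamma-cnR^{-d})}$. By \eqref{FK}, H\"older's inequality and stationarity, the left side is at most $\E Z_{0,t}(\1_{B_R},\1_{B_R})^n$.
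\end{proof}

As kernels, $e^{-T}\le e^{-H}\le e^{\lambda^2\|V\|_\infty}e^{-T}$. Use this on the first and last unit of time, apply the lemma, and let $t\to\infty$ and then $R\to\infty$. We find that the $n$th Lyapunov exponent exists and equals $\Gamma$. By scaling, $\Gamma=\eps^{-d}\gamma_n(\lambda)$. Therefore, with
\begin{equation*}
K:=1+T,\qquad\mu_n(\eps):=\sup_\Psi\frac{\ip{\Psi,V\Psi}}{\ip{\Psi,K\Psi}},
\end{equation*}
we have
\begin{equation}\label{iff}
\gamma_n(\lambda)\le\eps^d\quad\text{if and only if}\quad\mu_n(\eps)\le\lambda^{-2}.
\end{equation}

For a pair $I=\{i,j\}$, let $A_I$ be multiplication by $f_\eps(x_i-x_j)^{1/2}$. The operator $A\Psi:=(A_I\Psi)_I$ maps into $\sH:=\bigoplus_IL^2(\R^{nd})$, and $V=A^*A$. Hence
\begin{equation*}
\mu_n(\eps)=\|M\|,\qquad M:=AK^{-1}A^*=(A_IK^{-1}A_J)_{I,J}.
\end{equation*}
We write $M=D+O$, where $D$ is the diagonal part and $O$ the off-diagonal part of this matrix.

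Functions of the momenta $k=(k_1,\dots,k_n)$ are identified with Fourier multipliers. Thus $K=1+\sum_l|k_l|^d$. Given $I=\{i<j\}$, we use the coordinates
\begin{equation*}
p=\tfrac12(k_i-k_j),\qquad q=\big(k_i+k_j,\,(k_l)_{l\notin I}\big).
\end{equation*}
The operator $A_I$ commutes with every function of $q$. One such function is
\begin{equation*}
K_I:=1+2\big|\tfrac12(k_i+k_j)\big|^d+\sum_{l\notin I}|k_l|^d,
\end{equation*}
and for $d=1,2$ we have
\begin{equation}\label{KI}
\max(K_I,\,1+2|p|^d)\le K\le K_I+2|p|^d.
\end{equation}
The image of $(2\pi)^{-d}\d p$ under $p\mapsto2|p|^d$ is $\omega$ times Lebesgue measure on $(0,\infty)$.

For $m\geq0$ let $\Pi_m:=\1\{2^m\le K<2^{m+1}\}$. Let $\Lambda(R)$ be the projection in $\sH$ which multiplies the $I$th component by $\1\{K_I<R\}$.

\begin{lemma}\label{lem:fibre}
\begin{itemize}
\item[(a)] For every multiplier $g\ge0$, $\|A_IgA_I\|\le\sup_q(2\pi)^{-d}\int g\,\d p$.
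\item[(b)] If $1\le R\le\eps^{-d}$, then $\|(1-\Lambda(R))D\|\le\omega L-\omega\log R+c$. In particular $\|D\|\le\omega L+c$.
\item[(c)] Let $\tilde O_m$ have zero diagonal and off-diagonal entries $A_Ig_{IJ}\Pi_mK^{-1}A_J$, with multipliers $|g_{IJ}|\le1$. Then $\|\Lambda(R)\tilde O_m\|\le cn^2(2^{-m}R)^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
For fixed $q$, $A_IgA_I$ is a nonnegative operator in the variable $x_i-x_j$ with trace $(2\pi)^{-d}\int g\,\d p$. This proves (a).

For (b), we have $K^{-1}\le1/\max(R,2|p|^d)$ on $\{K_I\ge R\}$. Apply (a) to the part $|p|\le1/\eps$. The remaining part contributes at most $\eps^d\|f_\eps\|_\infty\le c$. The last claim is the case $R=1$.

For (c), put $\chi=\1\{K_I<R,\,K<2^{m+1}\}$. The $(I,J)$ entry of $\Lambda(R)\tilde O_m$ has norm at most $2^{-m}\|A_I\chi\|\|\chi A_J\|$. By (a), $\|A_I\chi\|^2\le c2^m$. The pair $J$ contains an index $l\notin I$, and $|k_l|^d<R$ on the support of $\chi$. So (a), applied to $J$, gives $\|\chi A_J\|^2\le cR$. The matrix has fewer than $n^2$ rows and columns, and (c) follows.
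\end{proof}

The last lemma is a mean-field bound, in the spirit of the arguments of L\'evy-Leblond \cite{LL} and Lieb and Yau \cite{LY}.

\begin{lemma}\label{lem:mf}
Let $w(x)=(2\pi)^{-d}\int_{|\xi|\le\varrho}e^{i\xi\cdot x}\d\xi$ for some $\varrho>0$. Then, as quadratic forms,
\begin{equation*}
\sum_{i<j}w(x_i-x_j)\le\frac na\,T+\frac n2\,w(0).
\end{equation*}
\end{lemma}

\begin{proof}
Let $\|\Psi\|_2=1$, let $(x_1,\dots,x_n)$ have density $|\Psi|^2$, and put $U=\E\sum_{i<j}w(x_i-x_j)$. We may assume $U\ge0$. Let $\rho_i$ be the conditional density of $x_i$ given the other points, and let $\eta_i=\sum_{j\ne i}\delta_{x_j}$. Applying \eqref{GN} in the $i$th variable gives $\E\|\rho_i\|_2^2\le\frac2a\ip{\Psi,|k_i|^d\Psi}$.

The form $(\rho,\eta)_w=\iint w(x-y)\rho(\d x)\eta(\d y)$ is nonnegative definite, and $(\rho,\rho)_w\le\|\rho\|_2^2$. Also $\sum_i\E(\eta_i,\eta_i)_w=n(n-1)w(0)+2(n-2)U$. Hence
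\begin{equation*}
2U=\sum_i\E(\rho_i,\eta_i)_w\le\frac n2\sum_i\E\|\rho_i\|_2^2+\frac1{2n}\sum_i\E(\eta_i,\eta_i)_w\le\frac na\ip{\Psi,T\Psi}+\frac n2w(0)+U.\qedhere
\end{equation*}
\end{proof}

\section{Proof of Theorem \ref{thm:ratio}.}

The following is the central estimate of the paper.

\begin{proposition}\label{prop:upper}
For all $n\ge2$ and $\eps\le1$, we have $\|O\|\le n/a+cn^{3/4}$. Hence
\begin{equation*}
\mu_n(\eps)\le\omega L+\frac na+cn^{3/4}.
\end{equation*}
\end{proposition}

\begin{proof}
The second claim follows from the first and Lemma \ref{lem:fibre}(b). Put $\delta=n^{-1/3}/8$. Call an index $i$ {\it fast} at $k$ if $|k_i|^d>\delta K(k)$. At each $k$ there are at most $1/\delta$ fast indices. Let $S_I(k)$ be the indicator that neither index of $I$ is fast, and let $\bar S_I=1-S_I$.

\medskip\noindent{\it Step 1: slow pairs.} We claim that
\begin{equation}\label{slow}
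\sum_I\|A_IS_I\Psi\|_2^2\le\Big(\frac na+cn\delta\Big)\ip{\Psi,K\Psi}.
\end{equation}
For $I=\{i,j\}$, let $k'$ be obtained from $k$ by adding $\xi$ to $k_i$ and subtracting it from $k_j$. Since $f_\eps$ is a probability density,
\begin{equation*}
\|A_IS_I\Psi\|_2^2\le(2\pi)^{-d}\iint S_I(k)S_I(k')\,|\hat\Psi(k)|\,|\hat\Psi(k')|\,\d\xi\,\d k.
\end{equation*}
Suppose that $S_I(k)S_I(k')=1$. Then $K(k)$ and $K(k')$ both lie between $1+\sum_{l\notin I}|k_l|^d$ and $(1-2\delta)^{-1}$ times this number. Their logarithms therefore differ by at most $3\delta$. So the set of $s\in\R$ for which both logarithms belong to $[s,s+1)$ has measure at least $1-3\delta$. For each such $s$,
\begin{equation*}
|\xi|^d\le(|k_i|+|k_i'|)^d\le12\delta e^s.
\end{equation*}
Define $\Psi_s$ by $\hat\Psi_s=|\hat\Psi|\1\{s\le\log K<s+1\}$, and let $w_s$ be the function of Lemma \ref{lem:mf} with $\varrho^d=12\delta e^s$. The integrand above is nonnegative, so we may enlarge the domain of integration to get
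\begin{equation*}
\|A_IS_I\Psi\|_2^2\le\frac1{1-3\delta}\int_\R\ip{\Psi_s,w_s(x_i-x_j)\Psi_s}\,\d s.
\end{equation*}
Sum over $I$ and apply Lemma \ref{lem:mf}. We have $w_s(0)\|\Psi_s\|_2^2\le c\delta\ip{\Psi_s,K\Psi_s}$ and $\int\ip{\Psi_s,K\Psi_s}\d s=\ip{\Psi,K\Psi}$. This proves \eqref{slow}.

\medskip\noindent{\it Step 2: pairs with a fast index.} We claim that for every $m$,
\begin{equation}\label{fast}
\sum_I\|A_I\bar S_I\Pi_m\Psi\|_2^2\le c\,\delta^{-1}(\log n)\,2^m\|\Psi\|_2^2.
\end{equation}
Let $j\in I$. Apply Lemma \ref{lem:fibre}(a) to $g=\1\{|k_j|^d\le2^{m+1}\}/(|k_j|^d+2^m/n)$. This shows that whenever $\Phi=\Pi_m\Phi$,
\begin{equation*}
\|A_I\Phi\|_2^2\le c\log n\,\ip{\Phi,(|k_j|^d+2^m/n)\Phi}.
\end{equation*}
For $I=\{i,j\}$, write $\bar S_I=\chi_{ij}+\chi_{ji}$, where $\chi_{ij}$ is an indicator which vanishes unless $i$ is fast. Use the last inequality with $\Phi=\chi_{ij}\Pi_m\Psi$ and sum over ordered pairs. On the support of $\Pi_m$,
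\begin{equation*}
\sum_{i\text{ fast}}\ \sum_{j}\big(|k_j|^d+2^m/n\big)\le3\cdot2^m/\delta,
\end{equation*}
and \eqref{fast} follows.

\medskip\noindent{\it Step 3: summing over scales.} Write $O=O'+O''$, where $O'$ has off-diagonal entries $A_IS_IK^{-1}S_JA_J$. The full matrix with these entries is nonnegative, and by \eqref{slow} its norm is at most $n/a+cn\delta$. The same then holds for its diagonal part. Thus $\|O'\|\le n/a+cn\delta$.

Next, $O''=\sum_mO''_m$, where $O''_m$ is the off-diagonal part of $U_mW_m^*+W_mU_m^*+W_mW_m^*$, with
\begin{equation*}
U_m=(A_IS_I\Pi_mK^{-1/2})_I,\qquad W_m=(A_I\bar S_I\Pi_mK^{-1/2})_I.
\end{equation*}
By \eqref{slow} and \eqref{fast}, $\|U_m\|^2\le cn$ and $\|W_m\|^2\le cn^{1/3}\log n$. Deleting the diagonal at most doubles a norm, so $\|O_m''\|\le cn^{2/3}(\log n)^{1/2}$.

Let $\Lambda_r=\Lambda(2^{r+1})-\Lambda(2^r)$. These projections are mutually orthogonal, sum to the identity, and vanish for $r<0$. Since $K_I\le K$, we have $\Lambda_rO''_m=O''_m\Lambda_r=0$ for $r>m$. Therefore
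\begin{equation*}
O''=\sum_{h,h'\ge0}\ \sum_m\Lambda_{m-h}O''_m\Lambda_{m-h'}.
\end{equation*}
For fixed $h,h'$, orthogonality shows that the norm of the inner sum is the supremum of the norms of its terms. Lemma \ref{lem:fibre}(c) applies to the self-adjoint operator $O''_m$, and so
\begin{equation*}
\|O''\|\le c\sum_{h,h'\ge0}\min\big\{n^{2/3}(\log n)^{1/2},\ n^22^{-\max(h,h')/2}\big\}\le cn^{2/3}(\log n)^{5/2}\le cn^{3/4}.\qedhere
\end{equation*}
\end{proof}

A trial function gives the matching lower bound.

\begin{proposition}\label{prop:lower}
For all $n\ge2$ and $\eps\le1/n$, we have $\mu_n(\eps)\ge\omega L+n/a-c\log n$.
\end{proposition}

\begin{proof}
By enlarging $c$, we may assume that $\eps$ is smaller than any given constant. Let $\phi=Q/\|Q\|_2$ and $v=\|\phi\|_4^4$, so that $\sE(\phi)=av/2$. Put $\Psi=\phi^{\otimes n}$ and $\zeta=A\Psi$. The functions $h_r(x)=\phi(x+r/2)\phi(x-r/2)$ satisfy
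\begin{equation*}
\|h_r\|_2^2\le v=\|h_0\|_2^2,\qquad\|h_r-h_0\|_2\le c|r|,\qquad\|h_r\|_{H^1}\le c.
\end{equation*}
Since $\|\zeta\|^2=\binom n2\int f_\eps(r)\|h_r\|_2^2\,\d r$, we get $\binom n2(v-c\eps)\le\|\zeta\|^2\le\binom n2v$.

Let $\tau=n^{-2}$, let $M^\tau=AK^{-1}e^{-2\tau K}A^*$, and let $D^\tau$ be its diagonal part. The operator $K^{-1}-K^{-1}e^{-2\tau K}=\int_0^{2\tau}e^{-sK}\d s$ preserves positivity, and $\zeta\ge0$. Dropping its off-diagonal contribution gives
\begin{equation}\label{three}
\ip{\zeta,M\zeta}\ge\ip{\zeta,D\zeta}+\ip{\zeta,M^\tau\zeta}-\|D^\tau\|\|\zeta\|^2.
\end{equation}
By Lemma \ref{lem:fibre}(a), $\|D^\tau\|\le c\log n$.

The equation for $Q$ gives $\partial_sP_sQ\ge-\|Q\|_\infty^2P_sQ$. Hence $e^{-\tau K}\Psi\ge e^{-c/n}\Psi$ pointwise. By the Cauchy--Schwarz inequality, and since $\eps\le1/n$,
\begin{equation*}
\ip{\zeta,M^\tau\zeta}\ge\frac{\ip{V\Psi,e^{-\tau K}\Psi}^2}{\ip{\Psi,K\Psi}}\ge\frac{e^{-c/n}\|\zeta\|^4}{1+nav/2}\ge\Big(\frac na-c\Big)\|\zeta\|^2.
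\end{equation*}

It remains to treat $D$. The Fourier transform of $A_I^2\Psi$ in the variable $x_i-x_j$ is
\begin{equation*}
g_p=\Big(\int f_\eps(r)e^{-ip\cdot r}h_r\,\d r\Big)\otimes\phi^{\otimes(n-2)}.
\end{equation*}
We have $\ip{g_p,K_Ig_p}\le cn$ and $\|g_p\|_2^2\ge v-c\eps(1+|p|)$. The latter is at least $v/2$ when $|p|\le c_1/\eps$, for a small $c_1$. By \eqref{KI} and Jensen's inequality,
\begin{equation*}
\ip{A_I^2\Psi,K^{-1}A_I^2\Psi}\ge\frac1{(2\pi)^d}\int_{|p|\le c_1/\eps}\frac{v-c\eps(1+|p|)}{2|p|^d+cn}\,\d p\ge v(\omega L-c\log n).
\end{equation*}
As $D\ge0$, it follows that $\ip{\zeta,D\zeta}\ge(\omega L-c\log n)\|\zeta\|^2$. Insert the three bounds into \eqref{three}.
\end{proof}

We now fix $n$ and remove the cutoff. For $d=2$ the next result can also be extracted from \cite{GQT}. Put $c_f=\omega\iint f(y)f(y')\log|y-y'|^{-d}\,\d y\,\d y'$.

\begin{proposition}\label{prop:limit}
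For each $n\ge2$ there is $\ell_n\in\R$, independent of $f$, such that $\mu_n(\eps)=\omega L+c_f+\ell_n+o(1)$ as $\eps\to0$.
\end{proposition}

\begin{proof}
We call the supremum of the spectrum of an operator its top. We use the following elementary fact twice. If a self-adjoint $2\times2$ block operator has diagonal blocks with tops $s>s'$, and off-diagonal blocks of norm at most $b$, then its top lies in $[s,\,s+b^2/(s-s')]$.

In the $I$th component of $\sH$, make the unitary change of variable $x_i-x_j=\eps y$. Then $\sH=L^2(\d y)\otimes\bigoplus_IL^2(\d q)$, and
\begin{equation*}
(A_I\Psi)(y,q)=f(y)^{1/2}(2\pi)^{-d/2}\int e^{i\eps p\cdot y}\hat\Psi(p,q)\,\d p.
\end{equation*}
Let $\mathsf P$ be the projection onto the unit vector $f^{1/2}$ in the first factor, and fix $R\ge2$. For each $m$, $A\Pi_m$ converges in norm as $\eps\to0$. Together with Lemma \ref{lem:fibre}(c), this shows that $\Lambda(R)O\Lambda(R)$ converges in norm. The limit is the tensor product of $\mathsf P$ with an operator independent of $f$.

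For fixed $q$, the $I$th entry of $D$ has kernel $f(y)^{1/2}G_q(\eps(y-y'))f(y')^{1/2}$, where $G_q$ is the convolution kernel of $K^{-1}$ as a function of $p$. The kernel of $(1+2|p|^d)^{-1}$ is $\omega\log|x|^{-d}+\text{const}+o(1)$ as $x\to0$. If $K_I<R$, then by \eqref{KI} the two multipliers differ by at most $R(1+2|p|^d)^{-2}$, which is integrable. Hence, uniformly over $K_I<R$ and bounded $y\neq0$,
\begin{equation*}
G_q(\eps y)=\omega L+\omega\log|y|^{-d}+g(q)+o(1),
\end{equation*}
with $g$ bounded and independent of $f$.

On the range of $\Lambda(R)$ we thus have $\Lambda(R)M\Lambda(R)=\omega L\,\mathsf P+N_R+o(1)$ in norm. Here $N_R$ is bounded, and its compression to the range of $\mathsf P$ is $c_f$ plus an operator independent of $f$. By the fact above, the top of $\Lambda(R)M\Lambda(R)$ is $\omega L+c_f+\ell_n(R)+o(1)$, with $\ell_n(R)$ independent of $f$. The number $\ell_n(R)$ is nondecreasing in $R$, and it is bounded by Proposition \ref{prop:upper}. Call its limit $\ell_n$.

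On the range of $1-\Lambda(R)$, the compression of $M$ has top at most $\omega L-\omega\log R+cn$, by Lemma \ref{lem:fibre}(b) and Proposition \ref{prop:upper}. Since $D$ commutes with $\Lambda(R)$, the off-diagonal blocks have norm at most $\|O\|\le cn$. So for large $R$, every limit point of $\mu_n(\eps)-\omega L-c_f$ lies between $\ell_n(R)$ and $\ell_n(R)+c(n)/\log R$. Let $R\to\infty$.
\end{proof}

The last ingredient compares three consecutive values of $n$.

\begin{proposition}\label{prop:clone}
For all $n\ge3$ and $\eps>0$,
\begin{equation*}
\frac{n+2}{\mu_{n+1}(\eps)}+\frac{n-2}{\mu_{n-1}(\eps)}\le\frac{2n}{\mu_n(\eps)}.
\end{equation*}
\end{proposition}

\begin{proof}
For a unit vector $\Psi$, $\ip{\Psi,T\Psi}$ is the increasing limit of $s^{-1}(1-\ip{\Psi,e^{-sT}\Psi})$ as $s\downarrow0$. Replace $\Psi$ by the square root of the symmetrisation of $|\Psi|^2$. This preserves $\ip{\Psi,V\Psi}$, and by the Cauchy--Schwarz inequality it does not decrease $\ip{\Psi,e^{-sT}\Psi}$. So in the definition of $\mu_n$ we may take $\Psi$ nonnegative, symmetric and normalised.

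Write $\Psi(x,y)=\Psi_0(y)\psi_y(x)$, with $x\in\R^d$, $y\in\R^{(n-1)d}$, $\Psi_0\geq0$ and $\|\psi_y\|_2=1$. Put
\begin{equation*}
\Psi_1=\Psi,\qquad\Psi_2(x,x',y)=\Psi_0(y)\psi_y(x)\psi_y(x').
\end{equation*}
For $j=0,1,2$, $\Psi_j$ is a unit vector for $n-1+j$ particles. Its kinetic energy in the $x$ variables is $j$ times that of $\Psi_1$. Its kinetic energy in the $y$ variables is
\begin{equation*}
\lim_{s\downarrow0}\frac1s\Big(1-\iint p_s^{\otimes(n-1)}(y-y')\Psi_0(y)\Psi_0(y')\ip{\psi_y,\psi_{y'}}^j\,\d y\,\d y'\Big).
\end{equation*}
Since $1+r^2\ge2r$, it follows that
\begin{equation*}
\ip{\Psi_0,K\Psi_0}+\ip{\Psi_2,K\Psi_2}\le2\ip{\Psi,K\Psi}.
\end{equation*}
By symmetry, the pairs which contain $x$ account for a fraction $2/n$ of $\ip{\Psi,V\Psi}$. As $f_\eps(x-x')\ge0$,
\begin{equation*}
\ip{\Psi_0,V\Psi_0}=\frac{n-2}n\ip{\Psi,V\Psi},\qquad\ip{\Psi_2,V\Psi_2}\ge\frac{n+2}n\ip{\Psi,V\Psi}.
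\end{equation*}
Now use $\ip{\Psi_j,K\Psi_j}\ge\ip{\Psi_j,V\Psi_j}/\mu_{n-1+j}$ for $j=0,2$, and optimise over $\Psi$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:ratio}.}
By \eqref{iff} and Proposition \ref{prop:limit},
\begin{equation}\label{gamma}
\omega\log\gamma_n(\lambda)=-\lambda^{-2}+c_f+\ell_n+o(1)\quad\text{as}\quad\lambda\to0.
\end{equation}
So $b_n$ exists, and $\log b_n=(\ell_n-\ell_2)/\omega$. Propositions \ref{prop:upper} and \ref{prop:lower} now give \eqref{bn}.

Insert $1/\mu_j=(\omega L)^{-1}-(c_f+\ell_j+o(1))(\omega L)^{-2}$ into Proposition \ref{prop:clone}. The leading terms cancel, and we are left with $(n+2)\ell_{n+1}+(n-2)\ell_{n-1}\ge2n\ell_n$. With $r_n:=\log(b_{n+1}/b_n)$, this reads $(n+2)r_n\ge(n-2)r_{n-1}$. Equivalently, $s_nr_n$ is nondecreasing, where $s_n:=(n+2)(n+1)n(n-1)$. For large $n$ and $1\le h\le n/2$, we deduce that
\begin{equation*}
r_n\sum_{j=0}^{h-1}\frac{s_n}{s_{n+j}}\le\log\frac{b_{n+h}}{b_n},\qquad\log\frac{b_n}{b_{n-h}}\le r_n\sum_{j=1}^h\frac{s_n}{s_{n-j}}.
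\end{equation*}
Both sums equal $h(1+O(h/n))$. By \eqref{bn}, both logarithms equal $\kappa h+O(n^{3/4})$. Taking $h=\lfloor n^{7/8}\rfloor$ gives $r_n=\kappa+O(n^{-1/8})$, which is \eqref{ratio}.
\qed

\section{Proofs of Theorems \ref{thm:moments} and \ref{thm:tail}.}

In this section $\lambda=\lambda_\eps$ satisfies \eqref{window}. Then $\lambda_\eps\to0$, $\Gamma\to\vartheta b_n$ for each $n$, and $\lambda_\eps^{-2}=\omega L+O(1)$ by \eqref{gamma}. To use Lemma \ref{lem:spec}(b) at a fixed time, we need to know that $\|\Psi\|_1$ does not vanish as $\eps\to0$.

\begin{lemma}\label{lem:L1}
There is a constant $c$ such that, for each $n\ge2$ and all small enough $\eps$, every unit vector $\Psi$ with $\ip{\Psi,H\Psi}\le0$ satisfies $\|\Psi\|_1^2\ge e^{-cn^3}$.
\end{lemma}

\begin{proof}
For $R\ge1$, let $G=(T+R)^{-1}$ and $\tilde G=(T+R-2R\,\1\{T>4R\})^{-1}$. By scaling and Proposition \ref{prop:upper}, for small $\eps$,
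\begin{equation*}
\|AGA^*\|=\mu_n(\eps R^{1/d})\le\omega L-\omega\log R+cn.
\end{equation*}
For each pair $I$ we have $0\le\tilde G-G\le4R\max(4R,2|p|^d)^{-2}$. Lemma \ref{lem:fibre}(a) therefore gives
\begin{equation*}
\|A(\tilde G-G)A^*\|\le\sum_I\|A_I(\tilde G-G)A_I\|\le cn^2.
\end{equation*}
Take $R=e^{c_1n^2}$ with $c_1$ large. Then $\lambda_\eps^2\|A\tilde GA^*\|\le1$, that is, $H+R\ge2R\,\1\{T>4R\}$. So at least half of the mass of $|\hat\Psi|^2$ lies in $\{T\le4R\}$. This set has volume at most $(cR)^n$, and $|\hat\Psi|\le\|\Psi\|_1$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:moments}.}
Lemma \ref{lem:spec}(a) with $R=1$ gives
\begin{equation*}
\limsup_{\eps\to0}\log\E X_\eps^n\le t\vartheta b_n+cn.
\end{equation*}
In particular all powers of $X_\eps$ are uniformly integrable as $\eps\to0$, so moments pass to the limit.

For small $\tau$, both $P_\tau u_0$ and $P_\tau\varphi$ are at least $e^{-c/\tau}$ on $B_1$. Also $e^{-\tau H}\ge e^{-\tau T}$ as kernels. By \eqref{FK},
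\begin{equation}\label{ends}
\E X_\eps^n\ge e^{-cn/\tau}\,\E Z_{0,t-2\tau}(\1_{B_1},\1_{B_1})^n.
\end{equation}
For large $n$ and small $\eps$, the function in Lemma \ref{lem:spec}(b) has $\ip{\Psi,H\Psi}\le0$, so Lemma \ref{lem:L1} applies to it. Hence
\begin{equation*}
\log\E X^n\ge(t-2\tau)\vartheta b_n-cn^3-cn/\tau.
\end{equation*}
Taking $\tau=b_n^{-1/2}$ proves the asymptotic formula. The two limits then follow from Theorem \ref{thm:ratio}.
\qed

\medskip
\noindent{\it Proof of Theorem \ref{thm:tail}.}
Let $\eta\in(0,1)$ and $n=\lfloor(1-\eta)\kappa^{-1}\log\log z\rfloor$. For large $z$, Theorem \ref{thm:moments} gives $\E X^n\le z$, and so $\P(X>z)\le z^{1-n}$. This proves the upper bound.

For the lower bound, we build a large value out of several smaller ones. Fix an integer $N\ge2$, put $s=t/(2N+1)$, and let $Y_j^\eps=Z_{(2j-1)s,2js}(\1_{B_1},\1_{B_1})$ for $1\le j\le N$. Let $k\le N$, and condition on the noise in the first $k$ of these time intervals. On the remaining intervals the flow averages to the heat semigroup, whose kernel is bounded below on compact sets. So the conditional expectation of $X_\eps$ is at least $c_NY_1^\eps\cdots Y_k^\eps$, with $c_N>0$ independent of $\eps$. Pass to a further subsequence along which $Y_1^\eps$ converges in law to some $Y$. Jensen's inequality and uniform integrability give
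\begin{equation}\label{convex}
\E(X-z)_+\ge\E(c_NY_1\cdots Y_k-z)_+\qquad\text{for } 1\le k\le N,
\end{equation}
where the $Y_j$ are independent copies of $Y$.

The proof of Theorem \ref{thm:moments} applies to $Y$, so $m_n:=\log\E Y^n\sim s\vartheta b_n$. Put $\varrho=(1-e^{-\kappa})/2$. By \eqref{ratio},
\begin{equation*}
\E[Y^n;\log Y<\varrho m_n+1]\le e^{\varrho m_n+1+m_{n-1}}=o(e^{m_n}).
\end{equation*}
Also $\E[Y^n;\log Y\ge m_{n+1}]\le1$. For large $n$ there is therefore an integer $h_n\in[\varrho m_n,m_{n+1}]$ such that
\begin{equation*}
\E[Y^n;h_n\le\log Y<h_n+1]\ge\frac{e^{m_n}}{2m_{n+1}}\ge e^n.
\end{equation*}
It follows that $\P(\log Y\ge h_n)\ge e^{-nh_n}$.

Given a large $z$, put $y=\log(2z/c_N)$, and let $n$ be the least integer with $\varrho m_n\ge y/N$. Then $n\sim\kappa^{-1}\log\log z$. Since $m_{n+1}/m_{n-1}\to e^{2\kappa}$, we have $y/N\le h_n\le c_1y/N$, with $c_1$ independent of $N$. Take $k=\lceil y/h_n\rceil\le N$ in \eqref{convex}. This gives
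\begin{equation*}
\E(X-z)_+\ge z\,\P(\log Y\ge h_n)^k\ge\exp\{-ny(1+c_1/N)\}.
\end{equation*}
By H\"older's inequality, the left side is at most $(\E X^N)^{1/N}\P(X>z)^{1-1/N}$. Hence
\begin{equation*}
\liminf_{z\to\infty}\frac{\log\P(X>z)}{\log z\,\log\log z}\ge-\frac1\kappa\cdot\frac{1+c_1/N}{1-1/N},
\end{equation*}
and we let $N\to\infty$.
\qed

\section{An extension.}

Up to now $\lambda$ has gone to zero before $n$ became large. Propositions \ref{prop:upper} and \ref{prop:lower} are uniform in $n$ and $\eps$, so the two limits can be taken together. This gives the critical counterpart of the rate $\lambda^{2\alpha/(\alpha-\beta)}n^{1+\alpha/(\alpha-\beta)}$.

\begin{theorem}\label{thm:uniform}
Let $\eta\in(0,1)$. For all small enough $\lambda$ and all integers $2\le n\le(1-\eta)a/\lambda^2$,
\begin{equation*}
\Big|\log\gamma_n(\lambda)-\kappa\Big(n-\frac a{\lambda^2}\Big)\Big|\le cn^{3/4}.
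\end{equation*}
\end{theorem}

\begin{proof}
Define $\eps_\pm$ by $\log\eps_\pm^d=\kappa(n-a\lambda^{-2})\pm c_1n^{3/4}$, with $c_1$ large. For small $\lambda$ we have $\eps_\pm\le1/n$ throughout the stated range. Propositions \ref{prop:upper} and \ref{prop:lower} give $\mu_n(\eps_+)\le\lambda^{-2}<\mu_n(\eps_-)$. Now use \eqref{iff}.
\end{proof}

Below the critical window, $X_\eps$ converges to its mean. Its moments nevertheless explode from a certain order on, and we can locate that order.

\begin{theorem}
Let $\lambda_\eps^2=\hat\lambda^2/(\omega L)$ with $0<\hat\lambda<1$, and put $\nu_*=(\hat\lambda^{-2}-1)/\kappa$. Suppose that $n=n(\eps)$ satisfies $n/L\to\nu>0$. If $\nu<\nu_*$, then $(\E X_\eps^n)^{1/n}$ stays bounded as $\eps\to0$. If $\nu>\nu_*$, then $(\E X_\eps^n)^{1/n}\ge\exp(\eps^{-c})$ for some $c>0$ and all small $\eps$.
\end{theorem}

\begin{proof}
Since $(\E X_\eps^n)^{1/n}$ is nondecreasing in $n$, we may assume that $\nu<\nu_*+1/\kappa$. Theorem \ref{thm:uniform} then gives $L^{-1}\log\Gamma\to\kappa(\nu-\nu_*)$. If $\nu<\nu_*$, then $\Gamma\to0$, and Lemma \ref{lem:spec}(a) gives the claim.

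If $\nu>\nu_*$, the function in Lemma \ref{lem:spec}(b) has $\ip{\Psi,H\Psi}\le0$ for small $\eps$. Hence $\ip{\Psi,T\Psi}\le\lambda_\eps^2\|V\|_\infty\le cn^2\eps^{-d}$. As at the end of the proof of Lemma \ref{lem:L1}, this gives $\|\Psi\|_1^2\ge e^{-cL^2}$. By \eqref{ends} with a small fixed $\tau$, we get $\log\E X_\eps^n\ge t\Gamma/2-cL^2$, and the claim follows.
\end{proof}

Hammer and Son also predict that $b_ne^{-\kappa n}$ converges, and that the rescaled density of the $n$-particle ground state approaches a multiple of $Q^2$. We have not proved these two statements.

\begin{thebibliography}{99}\small

\bibitem{BP} B. Bazak and D. S. Petrov. Energy of $N$ two-dimensional bosons with zero-range interactions. {\it New J. Phys.} 20 (2018), 023045.

\bibitem{CSZ} F. Caravenna, R. Sun and N. Zygouras. The critical 2d stochastic heat flow. {\it Invent. Math.} 233 (2023), 325--460.

\bibitem{Chen} X. Chen. Spatial asymptotics for the parabolic Anderson models with generalized time-space Gaussian noise. {\it Ann. Probab.} 44 (2016), 1535--1598.

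\bibitem{CN} C. Cosco and S. Nakajima. High moments of 2d directed polymers up to quasi-criticality. Preprint, 2025.

\bibitem{DFT} G. F. Dell'Antonio, R. Figari and A. Teta. Hamiltonians for systems of $N$ particles interacting through point interactions. {\it Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 60 (1994), 253--290.

\bibitem{DR} J. Dimock and S. G. Rajeev. Multi-particle Schr\"odinger operators with point interactions in the plane. {\it J. Phys. A} 37 (2004), 9157--9173.

\bibitem{FLO} M. Foondun, W. Liu and M. Omaba. Moment bounds for a class of fractional stochastic heat equations. {\it Ann. Probab.} 45 (2017), 2131--2153.

\bibitem{FL} R. L. Frank and E. Lenzmann. Uniqueness of non-linear ground states for fractional Laplacians in $\R$. {\it Acta Math.} 210 (2013), 261--318.

\bibitem{GN} S. Ganguly and K. Nam. Sharp moment and upper tail asymptotics for the critical 2d stochastic heat flow. Preprint, 2025.

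\bibitem{GQT} Y. Gu, J. Quastel and L.-C. Tsai. Moments of the 2D SHE at criticality. {\it Probab. Math. Phys.} 2 (2021), 179--219.

\bibitem{HS} H.-W. Hammer and D. T. Son. Universal properties of two-dimensional boson droplets. {\it Phys. Rev. Lett.} 93 (2004), 250408.

\bibitem{Kim} K. Kim. On the large-scale structure of the tall peaks for stochastic heat equations with fractional Laplacian. {\it Stochastic Process. Appl.} 129 (2019), 2207--2227.

\bibitem{LL} J.-M. L\'evy-Leblond. Nonsaturation of gravitational forces. {\it J. Math. Phys.} 10 (1969), 806--812.

\bibitem{LNR} M. Lewin, P. T. Nam and N. Rougerie. A note on 2D focusing many-boson systems. {\it Proc. Amer. Math. Soc.} 145 (2017), 2441--2454.

\bibitem{LY} E. H. Lieb and H.-T. Yau. The Chandrasekhar theory of stellar collapse as the limit of quantum mechanics. {\it Comm. Math. Phys.} 112 (1987), 147--174.

\bibitem{NR} P. T. Nam and N. Rougerie. Improved stability for 2D attractive Bose gases. {\it J. Math. Phys.} 61 (2020), 021901.

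\bibitem{Rajeev} S. G. Rajeev. A condensation of interacting bosons in two dimensional space. arXiv:hep-th/9905120.

\bibitem{Tsai} L.-C. Tsai. Stochastic heat flow by moments. arXiv:2410.14657.

\bibitem{Weinstein} M. I. Weinstein. Nonlinear Schr\"odinger equations and sharp interpolation estimates. {\it Comm. Math. Phys.} 87 (1983), 567--576.

\end{thebibliography}
\end{document}
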